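\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\newenvironment{proof}[1][]{\noindent{\bf Proof #1:\;}}{\hfill$\Box$\medskip}

\def\RR{\mathbb{R}}
\def\FF{\mathbb{F}}
\def\ZZ{\mathbb{Z}}
\def\spec{\mathscr{S}}
\def\calE{\mathcal{E}}
\def\one{\mathsf{1}}
\def\zero{\mathsf{0}}
\def\sv{\mathsf{v}}
\def\sw{\mathsf{w}}
\def\eps{\varepsilon}
\def\supp{{\rm supp}\,}

\title{The smallest rank on a spectrahedron\\ is hard to approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $\spec$ be a spectrahedron of $m\times m$ matrices that is known to contain a matrix of rank one. We prove that, for every $\eps>0$, it is NP-hard to find a matrix of rank at most $m^{1-\eps}$ in $\spec$. The same exponent holds for positive semidefinite matrix completion when a completion of rank two exists, and for Euclidean realization of a weighted graph that is realizable on a line. The exponent and the promised ranks are optimal. It follows that the exponent in the rank bound of Barvinok and Pataki cannot be improved in polynomial time, unless ${\rm P}={\rm NP}$. For completion, a polynomial gap persists when the prescribed entries need only be matched up to an inverse polynomial error. The reductions are deterministic and do not use the PCP theorem. They attach to every point of low rank a small finite set, which is then recognized through separating linear maps.
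\end{abstract}

\section{Introduction}

Let $A_1,\ldots,A_k$ be rational symmetric matrices of size $m$, and let $\beta_1,\ldots,\beta_k$ be rational numbers. They define the {\it spectrahedron}
\[
\spec=\{X\succeq 0 \;:\; {\rm trace}(A_iX)=\beta_i,\ i=1,\ldots,k\}.
\]
We write $\rho(\spec)$ for the smallest rank of a matrix in $\spec$, with $\rho(\emptyset)=+\infty$. Computing $\rho(\spec)$ is NP-hard. We ask how closely it can be approached.

\begin{problem}[Approximate rank minimization]\label{prob}
Given $\spec$ with $\rho(\spec)\leq d$, find a matrix of rank at most $r$ in $\spec$. For fixed $d$, how large must $r$ be for this to be possible in polynomial time?
\end{problem}

Two special cases are of particular interest. In {\it positive semidefinite completion}, each equation prescribes one entry of $X$. We need only the following instances. For a graph $G$ on $N$ vertices and $\eta\geq 0$, let
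\[
\spec_\eta(G)=\big\{X\succeq 0\;:\; |X_{ii}-1|\leq\eta \text{ for all } i,\ \ |X_{ij}+\tfrac12|\leq\eta \text{ for all edges } ij\big\}.
\]
We use the notation $\rho$ for these sets too. The points of $\spec_0(G)$ are the strict vector $3$-colorings of \cite{KMS}. If $G$ is $3$-colorable, three unit vectors at $120$ degrees show that $\rho(\spec_0(G))\leq 2$.

In {\it graph realization}, each edge of a graph has a prescribed length. One looks for a map from the vertices to $\RR^r$, not necessarily injective, that respects these lengths.

\subsection{Motivations}

Rank minimization models low-order controller design, factor analysis, sensor localization and phase retrieval; see \cite{RFP}. Convex heuristics succeed under assumptions on the data. Without such assumptions, the standard guarantee is that of Barvinok and Pataki \cite{Bar,Pat}: any point of $\spec$ can be moved to one of rank at most $\sqrt{2k}$. This bound makes no use of the existence of a solution of very small rank. Whether that information can be exploited has remained open. Even for completion, the hardness results known to us for fixed $d$ exclude only values of $r$ that are bounded in terms of $d$.

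\subsection{Contribution and outline}

We answer Problem \ref{prob} up to an arbitrarily small loss in the exponent. More precisely:
\begin{enumerate}
\item for general spectrahedra, a promise of rank one does not help;
\item for completion and realization, the smallest nontrivial promises do not help either, even when the data take only two values;
\item for completion, polynomial hardness survives inverse polynomial errors.
\end{enumerate}

The smallest rank is also central to the method of Henrion, Naldi and Safey El Din \cite{HNS}. They solve a linear matrix inequality by passing to the locus of smallest rank. There the inequality is traded for equations on a kernel, and the outcome is a finite set, encoded by the values of a linear form that separates its points. We use a similar passage from low rank to finite sets to prove hardness. We design spectrahedra in which every point of rank at most $r$ carries $O(r)$ genuine partial solutions of an NP-complete problem. Thanks to the separating form, matrices of size close to $r$ suffice to store them.

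Throughout, $0<\eps<1/2$ is fixed. Our first result is proved in Section \ref{sec:kernel}.

\begin{theorem}[Spectrahedra]\label{th:spec}
It is NP-hard to distinguish $\rho(\spec)\leq 1$ from $\rho(\spec)>\max\{m^{1-\eps},k^{1/2-\eps}\}$. Under the exponential time hypothesis, no polynomial-time algorithm distinguishes $\rho(\spec)\leq1$ from $\rho(\spec)>m/(\log_2 m)^2$.
\end{theorem}

That proof uses large numbers and equations relating many entries. To reach completion and realization, we replace the separating form by a small family of additive maps between finite groups.

\begin{theorem}[Completion and realization]\label{th:main}
For graphs on $N$ vertices, it is NP-hard to distinguish:
\begin{enumerate}
\item a $3$-colorable graph $G$, for which $\rho(\spec_0(G))\leq2$, from a graph with $\rho(\spec_0(G))>N^{1-\eps}$;
\item a graph with edge lengths in $\{1,2\}$ that is realizable in $\RR$ from one that has no realization in dimension at most $N^{1-\eps}$.
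\end{enumerate}
\end{theorem}

A feasible instance always has a solution of rank or dimension at most $N$, so the exponent is optimal. Completion to rank one, with prescribed diagonal, is solved by propagating signs, so the promised rank is optimal too.

\begin{theorem}[Completion with errors]\label{th:robust}
It is NP-hard to distinguish a $3$-colorable graph $G$ on $N$ vertices from a graph with $\rho(\spec_\eta(G))>N^{1/5}$, where $\eta=N^{-5}$.
\end{theorem}

Some restriction on $\eta$ is necessary. Indeed, semidefinite programming followed by a random projection \cite{JL} gives a point of $\spec_\eta(G)$ of rank $O(\eta^{-2}\log N)$. All three theorems imply hardness of the corresponding search problems, for any output format that can be checked in polynomial time.

The reduction behind Theorems \ref{th:main} and \ref{th:robust} is described in Section \ref{sec:red}. Its intermediate results are proved in Section \ref{sec:proofs}, and its size is estimated in Section \ref{sec:size}. Section \ref{sec:ex} contains an example.

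\subsection{Related works}

Saxe \cite{Saxe} proved that realization in any fixed dimension is NP-hard, with lengths in $\{1,2\}$. Peeters \cite{Pee} related low-rank completion to graph coloring. E.-Nagy, Laurent and Varvitsiotis \cite{ELV} proved that positive semidefinite completion to any fixed rank $d\geq2$ is NP-hard. These results concern $r=d$.

Hardt, Meka, Raghavendra and Weitz \cite{HMRW} obtained NP-hardness for $r=2d-1$, and left larger gaps open. The strongest earlier results known to us are due to Chawin and Haviv \cite{CH1,CH2}. For sufficiently large $d$ they reach $r=2^{\Omega(d)}$, and they give nearly optimal trade-offs for constant errors. Their reductions start from approximate coloring. That route cannot give the exponent $1-\eps$ for all $\eps$ with $d$ fixed, because $d$-colorable graphs can be colored efficiently with $O(N^{1-1/(d-1)})$ colors \cite{Wig}.

Several of our tools are known. Lemma \ref{lem:hankel} is classical in the truncated moment problem \cite{CF}. Proposition \ref{prop:hash} is the expander of Guruswami, Umans and Vadhan \cite{GUV}, in the additive form noted by Cheraghchi \cite{Che}. We prove both for completeness. Recovering sparse vectors from isolated coordinates is standard in compressed sensing \cite{BGIKS}. Maintaining a small set layer by layer recalls identity testing for branching programs \cite{RS}.

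Decoding a low-rank matrix into a short list of assignments appears, over $\FF_2$, in the work of Khot and Saket \cite{KS}. We also recall, without having been able to consult them, two preprints of 2026 in that spirit. One, by Guruswami, Ren and Tang, treats a rank-one promise problem over finite fields. The other, from OpenAI, uses power sums and Hankel matrices for the closest vector problem. Nothing below depends on them.

\subsection{Basic notation}

We write $[\,\cdot\,]$ for the truth value, $0$ or $1$, of a statement, and $\RR[t]_{\leq d}$ for the polynomials of degree at most $d$. Let $\Lambda$ be a finite abelian group and $u:\Lambda\to\RR^r$. We set $\|u\|^2=\sum_\sigma\|u(\sigma)\|^2$, and $\supp u$ is the set where $u$ is nonzero. For an additive map $h:\Lambda\to C$, the function $h_*u$ on $C$ is defined by $(h_*u)(c)=\sum_{h(\sigma)=c}u(\sigma)$.

\section{The kernel of a point of low rank}\label{sec:kernel}

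We first show how one kernel vector produces a finite set.

\begin{lemma}\label{lem:hankel}
Let $r\geq1$, and let $L$ be a linear form on $\RR[t]_{\leq4r}$. Suppose that the bilinear form $L(fg)$ on $\RR[t]_{\leq2r}$ is positive semidefinite of rank at most $r$. Then, on $\RR[t]_{\leq 4r-1}$, the form $L$ is integration against a nonnegative measure with at most $r$ atoms.
\end{lemma}

\begin{proof}
Let $q$ be a monic polynomial of smallest degree $d$ in the kernel, so that $d\leq r$. If $f$ is in the kernel and $\deg f\leq 2r-2$, then $L((tf)^2)=L(f\cdot t^2f)=0$. By semidefiniteness, $tf$ is in the kernel. Thus the kernel contains all multiples of $q$ of degree at most $2r-1$. Hence $L$ vanishes on all multiples of $q$ of degree at most $4r-1$.

On $\RR[t]_{\leq4r-1}$, the form $L$ is therefore induced by a linear form $\bar L$ on $\RR[t]/(q)$. By minimality of $d$, the bilinear form $\bar L(fg)$ is an inner product on this $d$-dimensional algebra. Multiplication by $t$ is self-adjoint for it. The spectral theorem gives $\bar L(p)=\sum_{i=1}^d\lambda_ip(t_i)$ with $\lambda_i\geq0$ and $t_i\in\RR$.
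\end{proof}

\begin{proof}[of Theorem \ref{th:spec}]
Let $a_1,\ldots,a_n,b$ be an instance of Subset Sum, and let $r\geq1$. We use matrices $X$ of size $m=2n(2r+1)$. Their diagonal blocks, of size $2r+1$, are indexed by $(j,\iota)$ with $1\leq j\leq n$ and $\iota\in\{0,1\}$. We require each diagonal block to be a Hankel matrix, so that it defines a linear form $L_{j,\iota}$ on $\RR[t]_{\leq4r}$. For $p=1,t,\ldots,t^{4r-1}$ and $1\leq j<n$, we also require
\begin{equation}\label{eq:flow}
\begin{aligned}
L_{1,0}(p)+L_{1,1}(p)&=p(0),\\
L_{j+1,0}(p)+L_{j+1,1}(p)&=L_{j,0}(p)+L_{j,1}(p(t+a_j)),\\
p(b)&=L_{n,0}(p)+L_{n,1}(p(t+a_n)).
\end{aligned}
\end{equation}
These are $k=O(nr^2)$ equations. They define a spectrahedron $\spec$, computable in time polynomial in $r$ and in the input size.

Suppose that $\sum x_ja_j=b$ with $x\in\{0,1\}^n$, and put $\sigma_j=\sum_{i\leq j}x_ia_i$. Let $\xi$ be the vector with blocks
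\begin{equation}\label{eq:xi}
\xi_{j,\iota}=[x_j=\iota]\,(1,\sigma_{j-1},\ldots,\sigma_{j-1}^{2r}).
\end{equation}
For $X=\xi\xi^T$ one has $L_{j,\iota}(p)=[x_j=\iota]\,p(\sigma_{j-1})$. Hence $X\in\spec$ and $\rho(\spec)\leq1$.

Conversely, let $X\in\spec$ have rank at most $r$. Lemma \ref{lem:hankel} attaches to each diagonal block a nonnegative measure $\mu_{j,\iota}$ with at most $r$ atoms. In each line of \eqref{eq:flow}, the difference of the two sides is a signed measure with at most $4r$ atoms, whose first $4r$ moments vanish. By the Vandermonde determinant it is zero, so \eqref{eq:flow} holds between measures. Since they are nonnegative, induction on $j$ shows that every atom of $\mu_{j,\iota}$ is a subset sum of $a_1,\ldots,a_{j-1}$. By the last line, $b$ is a subset sum.

Thus negative instances have $\rho(\spec)\geq r+1>m/(4n)$. For $r=n^{\lceil1/\eps\rceil}$ we have $m=O(r^{1+\eps})$ and $k=O(r^{2+\eps})$. This gives the first assertion for large $n$, and small instances can be solved directly.

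For $r=2^{\lceil2\sqrt n\rceil}$ we have $4n\leq(\log_2m)^2$. An algorithm as in the second assertion would solve Subset Sum in time $2^{O(\sqrt n)}$ times a polynomial in the input size. This contradicts the exponential time hypothesis, by the sparsification lemma \cite{IPZ} and the usual linear-size reduction from 3SAT.
\end{proof}

\section{Reduction}\label{sec:red}

\subsection{Preliminaries}

\subsubsection*{The source problem}

Positive 1-in-3-SAT is NP-complete \cite{Sch}. An instance has $n$ Boolean variables and $\ell\geq2$ clauses of three variables each. Exactly one variable in each clause must equal $1$. Let $\Gamma=\FF_3^\ell$, let $a_j\in\Gamma$ be the incidence vector of the $j$th variable, and let $b=(1,\ldots,1)$. A sum of three bits equals $1$ if and only if it is $1$ modulo $3$. So the instance is solvable if and only if $b$ is a subset sum of $a_1,\ldots,a_n$ in $\Gamma$.

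\subsubsection*{Event systems}

An {\it event system} consists of:
\begin{itemize}
\item a finite set $V$ with a distinguished element $\one$;
\item a set of pairs of distinct elements, called {\it disjoint pairs};
\item a set of triples $(\alpha,\beta,\gamma)$, with repetitions allowed, called {\it sums} and written $\alpha+\beta=\gamma$.
\end{itemize}
Its {\it size} $M$ is the number of elements plus the number of sums. Disjoint pairs are not counted, because they will cost edges but no vertices.

A {\it $\delta$-representation} in $\RR^r$ is a map $y:V\to\RR^r$ such that
\[
\big|\|y(\one)\|-1\big|\leq\delta,\qquad
|\langle y(\alpha),y(\beta)\rangle|\leq\delta,\qquad
\|y(\alpha)+y(\beta)-y(\gamma)\|\leq\delta,
\]
where the second condition is imposed on disjoint pairs and the third on sums. It is {\it exact} if $\delta=0$. It is {\it Boolean} if, in addition, it takes its values in $\{0,1\}\subset\RR$.

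\subsubsection*{Separating maps}

Let $(h_z)_{z\in Z}$ be a family of additive maps from $\Gamma$ to a finite abelian group $C$. We call it {\it $K$-isolating} if, for every $T\subset\Gamma$ with $\sharp T\leq K$, there is $z$ such that at least half of the elements of $T$ are alone in their fiber of $h_z|_T$.

We use the following family. Let $q$ and $H$ be powers of $3$, and let $s\geq1$. Let $E\in\FF_q[t]$ be irreducible of degree $\ell$. Identify $\Gamma$ with the polynomials in $\FF_3[t]$ of degree less than $\ell$, and put $f^{[i]}=f^{H^i}\bmod E$. For $Z=\FF_q$ and $C=\FF_q^s$, set
\begin{equation}\label{eq:hash}
h_z(f)=\big(f^{[0]}(z),\ldots,f^{[s-1]}(z)\big).
\end{equation}
These maps are additive, since $H$ is a power of the characteristic.

\subsection{Description of the reduction}

We define an event system $\calE$. Its elements are $\zero$, $\one$ and the symbols
\[
\sv(j,z,c,\iota)\quad(1\leq j\leq n),\qquad \sw(j,z,c)\quad(1\leq j<n),
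\]
for $z\in Z$, $c\in C$ and $\iota\in\{0,1\}$. We let $\sw(0,z,c)$ stand for $\one$ if $c=0$, and for $\zero$ otherwise. We let $\sw(n,z,c)$ stand for $\one$ if $c=h_z(b)$, and for $\zero$ otherwise.

The sums are $\zero+\zero=\zero$ and, for $1\leq j\leq n$ and all $z,c$,
\begin{align}
\sv(j,z,c,0)+\sv(j,z,c,1)&=\sw(j-1,z,c),\tag{S1}\\
\sv(j,z,c,0)+\sv(j,z,c-h_z(a_j),1)&=\sw(j,z,c).\tag{S2}
\end{align}
The disjoint pairs are
\begin{align}
&\{\sv(j,z,c,0),\ \sv(j,z',c',1)\}&&\text{for all } j,z,z',c,c',\tag{D1}\\
&\{\sw(j,z,c),\ \sw(j,z,c')\}&&\text{for } 1\leq j<n,\ \text{all } z, \text{ and } c\neq c'.\tag{D2}
\end{align}
The size of $\calE$ is $M=\Theta(n\,\sharp Z\,\sharp C)$.

\begin{center}
\fbox{\begin{minipage}{12cm}
\begin{center}{\large\sf Encode}\end{center}
{\bf Input:} vectors $a_1,\ldots,a_n,b\in\Gamma$ and parameters $q,H,s$.

{\bf Output:} a graph $G$, and a graph $G'$ with edge lengths.
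\begin{enumerate}
\item Tabulate the values $h_z(a_j)$ and $h_z(b)$ from \eqref{eq:hash}.
\item Write down the event system $\calE$.
\item Return the graphs given by Proposition \ref{prop:graphs}.
\end{enumerate}
\end{minipage}}
\end{center}

\subsection{Correctness}

\subsubsection*{Intermediate results}

The first result supplies the separating maps.

\begin{proposition}\label{prop:hash}
If $q\geq4\ell sH$, the family \eqref{eq:hash} is $H^s$-isolating.
\end{proposition}

The next two results recover a solution from a representation of low dimension.

\begin{proposition}\label{prop:exact}
Suppose that the family is $4r$-isolating and that $\calE$ has an exact representation in $\RR^r$. Then the instance is solvable.
\end{proposition}

\begin{proposition}\label{prop:approx}
Let $s=1$ and $R=(n^2+1)r$. Suppose that $q>n\ell R(2R+1)$. If $\calE$ has a $\delta$-representation in $\RR^r$ with $\delta\leq(168\,nM)^{-2}$, then the instance is solvable.
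\end{proposition}

The last result translates event systems into graphs.

\begin{proposition}\label{prop:graphs}
From an event system of size $M$, one can build in polynomial time a graph $G$ and a graph $G'$ with lengths in $\{1,2\}$. Each has between $M$ and $O(M)$ vertices, and the following holds.
\begin{enumerate}
\item If there is a Boolean representation, then $G$ is $3$-colorable and $G'$ is realizable in $\RR$.
\item For $0\leq\eta\leq1$, a matrix of rank at most $r$ in $\spec_\eta(G)$ yields a $C_0\sqrt\eta$-representation in $\RR^r$. Here $C_0$ is an absolute constant.
\item A realization of $G'$ in $\RR^r$ yields an exact representation in $\RR^r$.
\end{enumerate}
\end{proposition}

\subsubsection*{Theorem of correctness}

\begin{theorem}[Correctness of {\sf Encode}]\label{th:correct}
If the instance is solvable, then $G$ is $3$-colorable and $G'$ is realizable in $\RR$. If it is not, then:
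\begin{enumerate}
\item when $q\geq4\ell sH$ and $4r\leq H^s$, one has $\rho(\spec_0(G))>r$, and $G'$ is not realizable in $\RR^r$;
\item when $s$ and $q$ are as in Proposition \ref{prop:approx} and $C_0\sqrt\eta\leq(168\,nM)^{-2}$, with $\eta\leq1$, one has $\rho(\spec_\eta(G))>r$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $x$ be a solution, with partial sums $\sigma_j=\sum_{i\leq j}x_ia_i$. Give $\zero$ and $\one$ the values $0$ and $1$. Give $\sw(j,z,c)$ the value $[h_z(\sigma_j)=c]$, and $\sv(j,z,c,\iota)$ the value $[h_z(\sigma_{j-1})=c]\,[x_j=\iota]$. This is a Boolean representation, so Proposition \ref{prop:graphs} gives the first claim.

Assertion 1 follows from Propositions \ref{prop:hash}, \ref{prop:exact} and \ref{prop:graphs}. Assertion 2 follows from Propositions \ref{prop:approx} and \ref{prop:graphs}.
\end{proof}

\section{Proof of intermediate results}\label{sec:proofs}

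\subsection{Proof of Proposition \ref{prop:hash}}

We follow \cite{GUV}. Let $T\subset\Gamma$ with $1\leq\sharp T\leq H^s$. Put $A=q-\ell sH$ and $W=\{(z,h_z(f)):z\in\FF_q,\ f\in T\}$. We claim that $\sharp W\geq A\,\sharp T$.

Suppose not. For $0\leq i<\sharp T$, let $i_0,\ldots,i_{s-1}$ be the digits of $i$ in base $H$. Counting unknowns gives a nonzero polynomial
\[
Q=\sum_{i<\sharp T}p_i(t)\,Y_0^{i_0}\cdots Y_{s-1}^{i_{s-1}},\qquad p_i\in\FF_q[t],\quad \deg p_i<A,
\]
that vanishes on $W$. Since $E$ has no root in $\FF_q$, we may divide by a power of $E$ and assume that some $p_i$ is not a multiple of $E$.

For $f\in T$, the polynomial $Q(t,f^{[0]},\ldots,f^{[s-1]})$ has degree less than $q$ and vanishes on $\FF_q$. So it is zero. Reducing modulo $E$ gives $\sum_ip_if^i=0$ in the field $\FF_q[t]/(E)$. A nonzero polynomial of degree less than $\sharp T$ thus has $\sharp T$ roots. This contradiction proves the claim.

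As $A\geq\frac34q$, some $z$ satisfies $\sharp h_z(T)\geq\frac34\sharp T$. The number of fibers of $h_z|_T$ with exactly one element is then at least $2\,\sharp h_z(T)-\sharp T\geq\frac12\sharp T$.\hfill$\Box$

\subsection{Proof of Proposition \ref{prop:exact}}

\subsubsection*{Shift operators}

Let $P$ be an orthogonal projector of $\RR^r$, and let $a$ be an element of a finite abelian group. For $\RR^r$-valued functions on that group, define
\[
(U_{P,a}u)(\sigma)=(I-P)\,u(\sigma)+P\,u(\sigma-a).
\]
The two terms are orthogonal. For every additive map $h$, we obtain directly
\begin{equation}\label{eq:shift}
\begin{gathered}
\|U_{P,a}u\|=\|u\|,\qquad h_*U_{P,a}=U_{P,h(a)}\,h_*,\\
\supp U_{P,a}u\subset\supp u\cup(a+\supp u).
\end{gathered}
\end{equation}
Given a representation $y$ of $\calE$, we write
\[
v^\iota_{j,z}(c)=y(\sv(j,z,c,\iota)),\qquad w_{j,z}(c)=y(\sw(j,z,c)).
\]
We let $u_0:\Gamma\to\RR^r$ be the function equal to $y(\one)$ at $0$ and zero elsewhere.

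\subsubsection*{Proof of the proposition}

Let $y$ be exact, so that $y(\zero)=0$. Let $P_j$ be the orthogonal projector onto the span of all the vectors $v^1_{j,z}(c)$. Note that $P_j$ does not depend on $z$. By (D1) and (S1),
\[
v^1_{j,z}(c)=P_j\,w_{j-1,z}(c),\qquad v^0_{j,z}(c)=(I-P_j)\,w_{j-1,z}(c).
\]
Then (S2) reads $w_{j,z}=U_{P_j,h_z(a_j)}\,w_{j-1,z}$.

Define $u_j=U_{P_j,a_j}u_{j-1}$ on $\Gamma$. By \eqref{eq:shift}, the support of $u_j$ consists of subset sums of $a_1,\ldots,a_j$, and
\[
w_{j,z}=(h_z)_*u_j\qquad\text{for all } j \text{ and } z.
\]

We show by induction that $\sharp\supp u_j\leq2r$. This holds for $j=0$. If it holds for $j-1$, then $\sharp\supp u_j\leq4r$. So some $h_z$ isolates at least half of $\supp u_j$. Each isolated element gives its own nonzero value of $w_{j,z}$. But $w_{j,z}$ is nonzero at no more than $r$ points. For $j<n$ this is because its values are pairwise orthogonal in $\RR^r$, by (D2). For $j=n$ it holds by definition. Hence $\sharp\supp u_j\leq2r$.

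Finally, let $u^*$ be equal to $y(\one)$ at $b$ and zero elsewhere. The function $u_n-u^*$ has support of size at most $2r+1\leq4r$, and $(h_z)_*(u_n-u^*)=0$ for every $z$. If this support were not empty, an isolated element would give a nonzero value. Therefore $u_n=u^*$. In particular $b\in\supp u_n$, so $b$ is a subset sum.\hfill$\Box$

\subsection{Proof of Proposition \ref{prop:approx}}

We repeat the previous argument, and truncate at each step so that the errors grow only linearly. Put $\zeta=7M\sqrt\delta$. Note that $r\leq q\leq M$ and $\|y(\zero)\|\leq\delta$.

\subsubsection*{Approximate projectors}

We may assume $\delta>0$. Fix $j$, and let $B=\sum_{z,c}v^1_{j,z}(c)\,v^1_{j,z}(c)^T$. Let $P_j$ project onto the eigenspaces of $B$ with eigenvalue greater than $M\delta$.

If $v=v^1_{j,z}(c)$ and $g=(I-P_j)v$, then
\[
\|g\|^4=\langle g,v\rangle^2\leq g^TBg\leq M\delta\,\|g\|^2.
\]
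If $v=v^0_{j,z}(c)$, then (D1) gives $M\delta\,\|P_jv\|^2\leq v^TBv\leq M\delta^2$. So all the vectors $(I-P_j)v^1_{j,z}(c)$ and $P_jv^0_{j,z}(c)$ have norm at most $\sqrt{M\delta}$.

By (S1), the vectors $v^1_{j,z}(c)$ and $v^0_{j,z}(c)$ lie within $3\sqrt{M\delta}$ of $P_jw_{j-1,z}(c)$ and of $(I-P_j)w_{j-1,z}(c)$, respectively. Applying (S2) and summing squares over $c$, we get
\begin{equation}\label{eq:step}
\|w_{j,z}-U_{P_j,h_z(a_j)}\,w_{j-1,z}\|\leq\zeta.
\end{equation}

\subsubsection*{Approximate sparsity}

For $1\leq j\leq n$, at most $r$ points $c$ satisfy $\|w_{j,z}(c)\|^2>r\delta$. For $j=n$ this is clear. For $j<n$, by (D2), any $r+1$ such vectors would have a strictly diagonally dominant Gram matrix, which is impossible in $\RR^r$. Setting the other values to zero gives a function $\hat w_{j,z}$ with
\begin{equation}\label{eq:sparse}
\sharp\supp\hat w_{j,z}\leq r,\qquad\|w_{j,z}-\hat w_{j,z}\|\leq\sqrt{Mr\delta}\leq\zeta.
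\end{equation}

\subsubsection*{Proof of the proposition}

Define $u'_j=U_{P_j,a_j}u_{j-1}$. Let $u_j$ be obtained from $u'_j$ by keeping $R$ values of largest norm and setting the others to zero. These functions do not depend on $z$. Their supports consist of subset sums, and $\sharp\supp u'_j\leq2R$.

Since $s=1$, we have $h_z(f)=f(z)$. Two distinct elements of $\Gamma$ therefore collide for fewer than $\ell$ values of $z$. By the assumption on $q$, some $z$ makes $h=h_z$ injective on each of the $n$ sets $\supp u'_j\cup\{b\}$. Fix such a $z$, and put
\[
d_j=\|w_{j,z}-h_*u_j\|,\qquad d'_j=\|\hat w_{j,z}-h_*u'_j\|.
\]
Then $d_0\leq\zeta$. By \eqref{eq:shift}, \eqref{eq:step} and \eqref{eq:sparse}, we have $d'_j\leq d_{j-1}+2\zeta$.

Let $\theta$ be the largest norm of a value discarded at step $j$, with $\theta=0$ if there is none. If $\theta>0$, then $h_*u'_j$ has at least $R$ values of norm at least $\theta$. At least $R-r=n^2r$ of them lie outside $\supp\hat w_{j,z}$. Hence $d'_j\geq n\sqrt r\,\theta$.

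Discarding a value outside $\supp\hat w_{j,z}$ reduces the error at that point to zero. At the remaining points, of which there are at most $r$, it changes the error by at most $\theta$. Thus
\[
\|\hat w_{j,z}-h_*u_j\|\leq d'_j+\sqrt r\,\theta\leq(1+1/n)\,d'_j .
\]
With \eqref{eq:sparse}, this gives $d_j\leq(1+1/n)(d_{j-1}+3\zeta)$. Therefore
\[
d_n\leq(1+1/n)^n(3n+1)\,\zeta\leq12\,n\zeta\leq1/2 .
\]

If $b$ were not a subset sum, $h_*u_n$ would vanish at $h(b)$, by injectivity. We would then have $d_n\geq\|y(\one)\|\geq1-\delta>1/2$, a contradiction.\hfill$\Box$

\subsection{Proof of Proposition \ref{prop:graphs}}

In both constructions, repeated edges are kept once, and we denote a vertex and its position by the same symbol. When a Boolean representation is given, $[\alpha]$ is the value of $\alpha$.

\subsubsection*{The graph $G$}

Indices and colors lie in $\ZZ/3\ZZ$. The graph $G$ consists of:
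\begin{itemize}
\item a triangle $\{o_0,o_1,o_2\}$;
\item for each $\alpha\in V$, six vertices $\alpha_i,\bar\alpha_i$, with the triangle $\{\alpha_0,\alpha_1,\alpha_2\}$ and the three triangles $\{\alpha_i,\bar\alpha_i,o_{i+2}\}$;
\item the edge $\one_0\,o_0$;
\item for each disjoint pair, ordered arbitrarily as $(\alpha,\beta)$, the edges $\alpha_0\bar\beta_1$ and $\beta_2\bar\alpha_0$;
\item for each sum $\alpha+\beta=\gamma$, four new vertices $f,f',g,g'$, with the triangles
\[
\{\alpha_0,f,g\},\quad\{\gamma_0,f,g'\},\quad\{o_0,f',g\},\quad\{\beta_0,f',g'\}.
\]
\end{itemize}

Given a Boolean representation, color $o_i$ by $i$, $\alpha_i$ by $i+[\alpha]$, and $\bar\alpha_i$ by $i+1-[\alpha]$. The vertices $\alpha_i$ and $\bar\beta_{i+1}$ have the same color only if $[\alpha]=[\beta]=1$, which is excluded for disjoint pairs. For a sum, color $(f,f',g,g')$ by
\[
(2,2,1,1),\qquad(2,2,1,0),\qquad(0,1,2,2)
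\]
when $([\alpha],[\beta])$ is $(0,0)$, $(0,1)$, $(1,0)$, respectively. This coloring is proper.

Conversely, write a matrix of rank at most $r$ in $\spec_0(G)$ as the Gram matrix of vectors in $\RR^r$. The three vectors of a triangle add up to zero, since their sum has squared norm $3-3=0$. Put $y_i(\alpha)=\alpha_i-o_i$. Then
\[
y_0(\alpha)+y_1(\alpha)+y_2(\alpha)=0,\qquad
\bar\alpha_i=o_{i+1}-y_i(\alpha),\qquad
\langle y_i(\alpha),o_{i+2}\rangle=0 .
\]
An edge $\alpha_i\bar\beta_{i+1}$ therefore gives
\[
-\tfrac12=\langle o_i+y_i(\alpha),\,o_{i+2}-y_{i+1}(\beta)\rangle=-\tfrac12-\langle y_i(\alpha),y_{i+1}(\beta)\rangle .
\]
For a disjoint pair, $y_0(\alpha)$ is thus orthogonal to $y_1(\beta)$ and to $y_2(\beta)$, and hence to $y_0(\beta)$. For a sum, the four triangles give $\alpha_0-\gamma_0=g'-g=o_0-\beta_0$, that is, $y_0(\alpha)+y_0(\beta)=y_0(\gamma)$. Finally, $\|y_0(\one)\|^2=3$. So $y=y_0/\sqrt3$ is an exact representation.

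For a matrix in $\spec_\eta(G)$, all the vectors have norm at most $\sqrt2$, and each triangle has a sum of norm at most $3\sqrt\eta$. Each identity above uses a bounded number of triangles and edges. It therefore holds with error $O(\sqrt\eta)$. This proves Assertion 2.

\subsubsection*{The graph $G'$}

We use two devices.

A {\it midpoint} of an edge of length $2$ is a new vertex joined to both ends by edges of length $1$. In every realization it lies at the middle of that edge.

A {\it translation} starts from edges $pp'$ and $pp''$ of length $2$, where $p'=p''$ is allowed. It joins a vertex $p^*$ to $p'$ and to $p''$ by edges of length $2$. It also joins a midpoint of $pp'$ to a midpoint of $p''p^*$ by an edge of length $2$. The vectors $p''-p$ and $p^*-p'$, as well as their mean, then have length $2$. By strict convexity they are equal, so
\[
p^*=p'+p''-p .
\]
Conversely, this position of $p^*$ satisfies all the new constraints.

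Take a vertex $o$, which we place at the origin. The rest of $G'$ is built as follows.
\begin{itemize}
\item For each $\alpha\in V$, join two vertices $\alpha$ and $\bar\alpha$ to $o$ by edges of length $2$. Join midpoints of these two edges by an edge of length $2$. This forces $\bar\alpha=-\alpha$.
\item For each $\alpha\in V$, a translation creates a vertex $\alpha^+$ at $\alpha+\one$.
\item For each disjoint pair $(\alpha,\beta)$, add the edge $\alpha^+\bar\beta$ of length $2$.
\item For each sum $\alpha+\beta=\gamma$, two translations create new neighbors of $\alpha$ at $\alpha+\beta$ and at $\alpha+\one$. A third translation, based at $\alpha$ and with $p^*=\gamma$, forces $\gamma=\alpha+\beta+\one$.
\end{itemize}

Given a Boolean representation, placing $\alpha$ at $4[\alpha]-2$ extends to a realization in $\RR$.

Conversely, given a realization in $\RR^r$, put $y(\alpha)=(\alpha+\one)/4$. Then $\|y(\one)\|=1$, and all the sums hold. Since $\alpha$, $\beta$ and $\one$ have length $2$,
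\[
\|\alpha^+-\bar\beta\|^2=\|\alpha+\beta+\one\|^2=4+32\,\langle y(\alpha),y(\beta)\rangle .
\]
So disjoint pairs are orthogonal. This proves Assertion 3.

Both graphs have at least one and at most a bounded number of vertices for each element and each sum, and none for the disjoint pairs.\hfill$\Box$

\section{Complexity analysis}\label{sec:size}

The field $\FF_q$ and the polynomial $E$ can be constructed deterministically in time polynomial in $\ell$ and $\log q$, because the characteristic is fixed \cite{Sho}. Hence {\sf Encode} runs in time polynomial in $n$, $\ell$, $\log H$ and $q^{s+1}$. Each output graph has $N=\Theta(nq^{s+1})$ vertices. It remains to choose the parameters. We may assume that $n$ is large.

\medskip

\begin{proof}[of Theorem \ref{th:main}]
Fix $s$ with $(s+2)(1-\eps)<s$. Let $H$ be the least power of $3$ with $H\geq(n\ell)^{s+1}$. Let $q$ be the least power of $3$ with $q\geq4\ell sH$, and put $r=\lfloor H^s/4\rfloor$. The reduction takes polynomial time, and
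\[
N=O\big(n\,\ell^{s+1}H^{s+1}\big)=O(H^{s+2}),
\]
with constants depending only on $s$. Thus $N^{1-\eps}\leq r$ for large $n$. We conclude by Assertion 1 of Theorem \ref{th:correct}.
\end{proof}

\begin{proof}[of Theorem \ref{th:robust}]
Take $s=H=1$, $r=(n\ell)^{12}$ and $R=(n^2+1)r$. Let $q$ be the least power of $3$ exceeding $n\ell R(2R+1)$. Then
\[
N=O(nq^2)=O(n^{11}\ell^2r^4)=O(r^{4+11/12}),
\]
so $N^{1/5}\leq r$ for large $n$. Moreover, $n\leq r^{1/12}$ and $r\leq M\leq N$, which gives $(nM)^2\leq N^{13/6}$. For $\eta=N^{-5}$ and large $n$, it follows that
\[
C_0\sqrt\eta=C_0N^{-5/2}\leq(168\,nM)^{-2}.
\]
We conclude by Assertion 2 of Theorem \ref{th:correct}.
\end{proof}

\section{An example: Grigoriev's knapsack}\label{sec:ex}

A negative instance need not give an empty spectrahedron. Fix $r$, and consider the Subset Sum instance $a_1=\cdots=a_n=2$, $b=n$, with $n$ odd. It has no solution.

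Grigoriev \cite{Gri} proved that, when $n$ is large enough in terms of $r$, there is a linear form $\Phi$ on the polynomials in $x_1,\ldots,x_n$ of degree at most $4r+2$ with the following properties. It satisfies $\Phi(1)=1$ and is nonnegative on squares. It vanishes on the multiples of $x_j^2-x_j$ and of $2\sum_j x_j-n$ within this degree.

Read the entries of \eqref{eq:xi} as polynomials in $x$, with $[x_j=1]=x_j$ and $[x_j=0]=1-x_j$. Applying $\Phi$ entrywise to $\xi\xi^T$ gives a positive semidefinite matrix with Hankel diagonal blocks that satisfies \eqref{eq:flow}. So the spectrahedron of Section \ref{sec:kernel} is not empty. By the proof of Theorem \ref{th:spec}, all its points have rank greater than $r$. In this example it is the rank, and not feasibility, that reveals the absence of a solution.

\section{Conclusion}

Unless ${\rm P}={\rm NP}$, knowing that a solution of very small rank exists does not allow an efficient algorithm to improve the exponent of the trivial rank bound, nor that of Barvinok and Pataki. This holds for general spectrahedra, for positive semidefinite completion and for graph realization, each under its smallest nontrivial promise.

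Two questions are not settled here. First, Proposition \ref{prop:graphs} uses positivity to enforce linear relations, so our results say nothing about completion without a semidefinite constraint. Second, the exponents in Theorem \ref{th:robust} are not optimized. We do not know whether the rank $\eta^{-2}$ given by random projection is optimal, up to lower-order factors, for inverse polynomial errors $\eta$.

\end{document}
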